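\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[authoryear]{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{property}{Property}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\E}{\mathrm{E}}
\newcommand{\Prob}{\mathrm{P}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Nor}{\mathrm{N}}
\newcommand{\logit}{\mathrm{logit}\,}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\hP}{\hat{P}}
\newcommand{\gEB}{\hat{\gamma}^{\mathrm{EB}}}
\newcommand{\gJK}{\hat{\gamma}^{\mathrm{JK}}}

\begin{document}

\title[Entropy Balancing with Many Moments]{Entropy Balancing is Doubly
  Robust and Efficient up to the Optimal Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Entropy Balancing (EB) weights the controls of an observational study so
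that $p$ covariate moments agree exactly with those of the treated. Its
double robustness and efficiency were established for fixed $p$. We show
that both properties hold whenever $p=o(n)$, with no sparsity, penalty or
sample splitting. Double robustness needs only a nondegeneracy condition
on the moment functions. Efficiency needs exponential tails, and we show
that heavier tails do not suffice. The range $p=o(n)$ is optimal: beyond
it, no exactly balancing weights are efficient. For Gaussian covariates
with $p$ proportional to $n$, we find the threshold for the existence of
the weights and the limiting bias and variance. For H\"older models, we
determine how much smoothness EB with piecewise polynomials needs, and we
show that a jackknifed EB, whose weights remain positive and balanced, is
efficient down to the minimax smoothness threshold.
\end{abstract}

\maketitle

\section{Introduction}
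\label{sec:introduction}

In an observational study the treated and control units usually differ in
their covariates, and their outcomes can be compared only after this
difference is removed. A standard remedy is to weight the controls, for
instance by the odds of the propensity score \citep{rosenbaum1983}.
Following \citet{robins1994} and \citet{hahn1998}, one asks two things of
the resulting estimator.

\begin{property}[double robustness]
\label{property:dr}
The estimator is consistent as soon as one of the two working models, for
the propensity score and for the outcome, is correct.
\end{property}

\begin{property}[efficiency]
\label{property:eff}
When both models are correct, the estimator is asymptotically linear with
the efficient influence function.
\end{property}

\emph{Entropy Balancing} \citep[EB;][]{hainmueller2012} chooses the weights
of largest entropy among those that balance $p$ moments of the covariates
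exactly. It is closely related to calibration in surveys
\citep{deville1992} and to the tilting estimator of \citet{graham2012}.
The main theorem of \citet{zhao2017} gives Properties \ref{property:dr} and
\ref{property:eff} for EB when $p$ is fixed. Each additional moment makes
the two models more plausible, so one would like to know how many moments
a sample of size $n$ can support.

Later work lets $p$ grow, mostly for the average treatment effect or a
mean with missing data. The usual argument bounds the error of the fitted
weights uniformly over the covariates. It multiplies an estimation error
$\sqrt{p/n}$ by an envelope of order at least $\sqrt p$, and so it needs
$p^2=o(n)$; see \citet{han2026} for a recent condition of this type. For
inverse probability weighting by maximum likelihood the quadratic barrier
is real. Bias corrections move it to $p$ of order about $n^{2/3}$
\citep{su2023,lin2024}. Larger dimensions have been reached with
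least squares, whose weights are linear and may be negative
\citep{belloni2015,newey2018}, with sparsity and approximate balance
\citep{athey2018,tan2020}, and with augmented or debiased estimators under
proportional asymptotics \citep{jiang2022,celentano2023,yang2026}.

A parallel literature measures complexity by smoothness. Let the propensity
score and the outcome regression have H\"older smoothness $s_e$ and $s_g$
in $d$ variables. Efficiency of balancing weights was proved by
\citet{chan2016} for $s_e>13d$ and $s_g>3d/2$, by \citet{wang2020} for
$s_e>d$ and $s_g>d/2$, and by \citet{fan2023} for smoothness above $3d/4$.
Kernel weights need an outcome regression in a reproducing kernel Hilbert
space, which corresponds to $s_g>d/2$ \citep{hirshberg2019}. The minimax
threshold is $s_e+s_g=d/2$ \citep{robins2009}, and higher order influence
function estimators are efficient everywhere above it \citep{liu2017}.

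In this paper we show that EB has Properties \ref{property:dr} and
\ref{property:eff} whenever $p=o(n)$, and that neither property extends
further in general. The main reason is that a control unit can only
\emph{lower} its own fitted weight. Each weight is therefore dominated by
a leave-one-out weight, and no uniform bound is needed. The same argument
gives an expansion of the estimator that allows both models to be wrong.
We then describe the proportional regime for Gaussian covariates, and we
find the exact smoothness requirement of EB with piecewise polynomials.
For $s_e=s_g=s$ it is $s>d/3$, and a jackknife lowers it to the optimal
$s>d/4$. Table \ref{tab:summary} collects the results.

\begin{table}[t]
\centering
\small
\begin{tabular}{llll}
\hline
Conclusion & Condition & Proved in & Sharp by\\
\hline
Consistent, either model correct & $p=o(n)$ & Thm.~\ref{thm:main} & Thm.~\ref{thm:gauss}\\
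Efficient, both models correct & $p=o(n)$ & Thm.~\ref{thm:main} & Prop.~\ref{prop:converse}\\
Asymptotically linear, outcome model & $p=o(n)$ & Thm.~\ref{thm:expansion} & Prop.~\ref{prop:converse}\\
Asymptotically linear, propensity model & $p=o(\sqrt n)$ & Thm.~\ref{thm:expansion} & Ex.~\ref{ex:bias}\\
Efficient, H\"older models & $s_e+2s_g>d$ & Thm.~\ref{thm:holder} & Thm.~\ref{thm:holder}\\
The same with the jackknife & $s_e+s_g>d/2$ & Thm.~\ref{thm:holder} & minimax bound\\
\hline
\end{tabular}
\medskip
\caption{What EB achieves, under the regularity conditions of the cited
results.}
\label{tab:summary}
\end{table}

\section{Setting}
\label{sec:setting}

We observe $n$ independent copies of $(X,T,Y)$, where $X$ is a vector of
covariates, $T\in\{0,1\}$ is the treatment, and $Y=Y(T)$ is one of two
potential outcomes. The estimand is the average treatment effect on the
treated,
\[
\gamma=\E[Y(1)|T=1]-\mu,\qquad \mu=\E[Y(0)|T=1].
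\]
Let $\pi=\Prob(T=1)$, $e(x)=\Prob(T=1|X=x)$, $g_0(x)=\E[Y(0)|X=x]$ and
$\varepsilon=Y(0)-g_0(X)$. For $t=0,1$, write $P_tf=\E[f|T=t]$, and write
$\hP_tf$ for the average of $f$ over the $n_t$ units with $T_i=t$. The
density ratio of the covariates in the two groups is
\[
r(x)=\frac{1-\pi}{\pi}\cdot\frac{e(x)}{1-e(x)}.
\]
Given moment functions $c_1,\dots,c_p$, let $\F$ be the span of
$1,c_1,\dots,c_p$. The propensity score model is $\logit e(\cdot)\in\F$, or
equivalently $\log r\in\F$. The outcome model is $g_0\in\F$. We put
$\|f\|=(P_1f^2)^{1/2}$ and $\|f\|_m=(P_0|f|^m)^{1/m}$.

The law of the data, the moment functions and $p\ge1$ may all change with
$n$. The constant $K\ge3$ does not, and neither does the generic constant
$C$. ``With high probability'' means with probability tending to one. We
assume throughout that $\Var(Y(t)|T=1)\le K$ for $t=0,1$, and that
$1,c_1,\dots,c_p$ are linearly independent elements of $L^2(P_1)$.

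\begin{assumption}[strong ignorability]
\label{as:ign}
$(Y(0),Y(1))\perp T\mid X$.
\end{assumption}

\begin{assumption}[uniform overlap]
\label{as:overlap}
$0<e(X)<1$, $1/K\le\pi\le1-1/K$, and $\sup_nP_1(r>M)\to0$ as $M\to\infty$.
\end{assumption}

\begin{assumption}[nondegeneracy]
\label{as:nondeg}
$\|f\|\le K\,P_1|f|$ for all $f\in\F$.
\end{assumption}

When the law and $\F$ are fixed, Assumption \ref{as:overlap} reduces to
$0<e(X)<1$, and Assumption \ref{as:nondeg} is automatic. For efficiency we
use a stronger condition.

\begin{assumption}[exponential tails]
\label{as:tails}
$P_t\exp(|f|/K)\le2$ for $t=0,1$ and all $f\in\F$ with $\|f\|=1$.
\end{assumption}

By H\"older's inequality, Assumption \ref{as:tails} implies Assumption
\ref{as:nondeg} with a larger $K$. It covers, for example, moment functions
that are jointly log-concave in each group, with comparable covariance
matrices and a bounded standardized mean difference.

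The efficient influence function of $\gamma$ is
\[
\psi=\frac{T}{\pi}\{Y-g_0(X)-\gamma\}-\frac{1-T}{1-\pi}\,r(X)\{Y-g_0(X)\},
\]
and $\E\psi^2$ is the variance bound of \citet[Theorem 1]{hahn1998}. We
call $\hat\gamma$ \emph{efficient} if
$\hat\gamma-\gamma=n^{-1}\sum_i\psi_i+o_p(n^{-1/2})$. Since $n_1/n\to\pi$
at rate $n^{-1/2}$, when $P_0r^2\varepsilon^2$ is bounded we have
\begin{equation}
\label{eq:two-sample}
\frac1n\sum_{i=1}^n\psi_i=\hP_1(Y-g_0-\gamma)-\hP_0(r\varepsilon)+o_p(n^{-1/2}).
\end{equation}

\section{Entropy Balancing}
\label{sec:eb}

It is convenient to scale the weights $w_i$ of the controls as
$W_i=n_0w_i$. We call $W$ \emph{balanced} if $\hP_0(Wf)=\hP_1f$ for all
$f\in\F$. The EB weights $\hat W=n_0w^{\mathrm{EB}}$ solve
\begin{equation}
\label{eq:primal}
\underset{W}{\mathrm{minimize}}\quad\hP_0(W\log W)\qquad
\text{subject to}\quad W>0,\quad W\text{ balanced},
\end{equation}
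and the estimators are $\hat\mu=\hP_0(\hat WY)$ and $\gEB=\hP_1Y-\hat\mu$.
The dual problem is to minimize the convex function
\begin{equation}
\label{eq:dual}
L(f)=\hP_0e^f-\hP_1f,\qquad f\in\F.
\end{equation}
If $\hat f$ minimizes $L$, the first order condition says that
$\hat W_i=e^{\hat f(X_i)}$ is balanced. Every balanced $W\ge0$ then satisfies
the identity of \citet{csiszar1975},
\[
\hP_0(W\log W)-\hP_0(\hat W\log\hat W)=\hP_0\{W\log(W/\hat W)\}\ge0.
\]
So $\hat W$ solves \eqref{eq:primal}, even among nonnegative weights.
Conversely, a solution of \eqref{eq:primal} has this form by the Lagrange
multiplier rule.

The population counterpart of $\hat f$ is the minimizer $f^*$ of
$P_0e^f-P_1f$ over $\F$. Under Assumptions \ref{as:overlap} and
\ref{as:nondeg} it exists and $\|f^*\|\le C$ (Appendix
\ref{app:expansion}). Let $r^*=e^{f^*}$. The outcome regression that EB
fits implicitly is the function $g^*\in\F$ determined by
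\begin{equation}
\label{eq:projection}
P_0(r^*\rho f)=0\quad\text{for all }f\in\F,\qquad\text{where }\rho=g_0-g^*.
\end{equation}
Under the propensity score model $r^*=r$, and under the outcome model
$\rho=0$.

\section{Properties of Entropy Balancing}
\label{sec:properties}

Our main theorem extends both claims of \citet[Theorem 1]{zhao2017} to all
$p=o(n)$.

\begin{theorem}
\label{thm:main}
Let Assumptions \ref{as:ign}--\ref{as:nondeg} hold and let $p=o(n)$. Then
the EB weights exist with high probability.
\begin{enumerate}
\item Suppose $\Var(Y(0)|X)\le K$ and $\sup_x|g_0(x)-f(x)|\le K$ for some
$f\in\F$. If $\logit e(\cdot)\in\F$ or $g_0\in\F$, then
$\gEB-\gamma\to0$ in probability.
\item Suppose Assumption \ref{as:tails} holds, $\logit e(\cdot)\in\F$, and
$P_0\{r^q(1+|Y|^q)\}\le K$ for some fixed $q>2$. Then
\[
\gEB-\gamma=O_p(n^{-1/2}+p/n).
\]
If also $g_0\in\F$, then $\gEB$ is efficient.
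\end{enumerate}
\end{theorem}

The outcome conditions in the first claim hold for any bounded outcome. No
model for $Y(1)$ is needed in either claim. The full proof is in Appendix
\ref{app:proofs}; here are the ideas.

\begin{proof}[Outline of the proof]
For the first claim we construct balanced weights that are close in relative
entropy to a truncation of $r$. The EB weights are at least as good as
these. Their entropy prevents any single weight from being large, which
suffices under the outcome model. Under the propensity score model, EB also
minimizes the relative entropy to $r$, so its weights are close to $r$ in
$L^1$.

Efficiency requires closeness in $L^2$. Let $\hat f_i$ minimize
\eqref{eq:dual} after the term of control $i$ is removed. We show that
\begin{equation}
\label{eq:monotone}
\hat f(X_i)\le\hat f_i(X_i),
\end{equation}
and that the gap is of order $p/n$. The function $\hat f_i$ is independent
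of $X_i$ and lies within $O_p(\sqrt{p/n})$ of $f^*$. Assumption
\ref{as:tails} therefore controls all moments of $\hat W_i/r^*(X_i)$.
\end{proof}

Leave-one-out arguments for high dimensional M-estimators are due to
\citet{elkaroui2013}, and our lower bounds on the curvature of $L$ follow
the small-ball method of \citet{mendelson2015}. The second claim is a
special case of the next result, which assumes neither model.

\begin{theorem}
\label{thm:expansion}
Let Assumptions \ref{as:ign}, \ref{as:overlap} and \ref{as:tails} hold, let
$p=o(n)$, and suppose $P_0\{(r^*)^q(1+|Y|^q)\}\le K$ for some fixed $q>2$.
Put $q'=1+q/2$. Then $\|g^*\|+\|r^*\rho\|_{q'}\le C$, and
\begin{equation}
\label{eq:expansion}
\begin{aligned}
\hat\mu-\mu={}&P_0\{(r^*-r)\rho\}+(\hP_1-P_1)g^*+\hP_0\{r^*(Y-g^*)\}\\
&+O_p\Big(\frac pn\,\|r^*\rho\|_{q'}\Big)+o_p(n^{-1/2}).
\end{aligned}
\end{equation}
\end{theorem}

The first term on the right is the product of the two specification errors.
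The next two are centered averages with variance $O(1/n)$. The dimension
enters only through $p/n$ times the error of the \emph{outcome} model.
Thus EB is asymptotically linear for all $p=o(n)$ under the outcome model
alone, and for $p=o(\sqrt n)$ under the propensity score model alone.
Example \ref{ex:bias} shows that this asymmetry is real. If the moment
functions are sub-Gaussian, the bound $\|f^*\|\le C$ makes all moments of
$r^*$ bounded, whatever the true propensity score is.

To prove the second claim of Theorem \ref{thm:main}, set $r^*=r$ in
\eqref{eq:expansion}, which gives the rate. If also $\rho=0$, then
\eqref{eq:expansion} and \eqref{eq:two-sample} give efficiency.

The range $p=o(n)$ cannot be enlarged for any design covered by the theorem,
and no other choice of balancing weights would help.

\begin{proposition}
\label{prop:converse}
Let Assumptions \ref{as:ign}, \ref{as:overlap} and \ref{as:tails} hold.
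Suppose $g_0\in\F$, $P_0r^q\le K$ for some fixed $q>2$,
$\E[\varepsilon^2|X]\ge1/K$ and $\E[\varepsilon^4|X]\le K$. Let $W$ be any
real weights that depend only on $(X_i,T_i)_{i\le n}$ and are balanced with
high probability. If $p/n\not\to0$, then $\hP_1Y-\hP_0(WY)$ is not
efficient.
\end{proposition}

\section{Examples}
\label{sec:examples}

\subsection{Gaussian Covariates}
\label{sec:gauss}

We first ask what happens when $p$ is proportional to $n$. Let $c(X)=X$,
with $X\sim\Nor(0,I_p)$ among the controls and $X\sim\Nor(\theta,I_p)$ among
the treated, and let Assumption \ref{as:ign} hold. The propensity score
model is then correct. Any other common covariance reduces to this case by
an affine map. Fix $\pi$ and $\nu=|\theta|$, suppose
$p/\{(1-\pi)n\}\to\kappa\in(0,\infty)$, and put
\[
\Delta^2=\nu^2+\kappa(1-\pi)/\pi.
\]
With $Z\sim\Nor(0,1)$, define
\[
\Delta_*^2(\kappa)=\frac{\kappa t}{\E(Z-t)_+},\quad\text{where }\Prob(Z>t)=\kappa,
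\]
for $\kappa<1/2$, and $\Delta_*^2(\kappa)=0$ for $\kappa\ge1/2$. Consider
the following problem over square integrable $\omega=\omega(Z)\ge0$:
\begin{equation}
\label{eq:limit}
\text{minimize }\ \E[\omega\log\omega]\quad\text{subject to}\quad
\E\omega=1,\quad\E[Z\omega]\ge(\Delta^2+\kappa\E\omega^2)^{1/2}.
\end{equation}

\begin{theorem}
\label{thm:gauss}
If $\Delta^2>\Delta_*^2(\kappa)$, then with high probability there are no
nonnegative balanced weights. If $\Delta^2<\Delta_*^2(\kappa)$, then the EB
weights exist with high probability, \eqref{eq:limit} has a unique solution
$\omega$, and the following hold.
\begin{enumerate}
\item $\hP_0\hat W^2\to\E\omega^2$ in probability. If $\varepsilon$ is
independent of $X$ and has a fixed law with variance $\sigma^2$, then
$\sqrt{n_0}\,\hP_0(\hat W\varepsilon)$ converges in law to
$\Nor(0,\sigma^2\E\omega^2)$, conditionally on the covariates.
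\item Let $\nu>0$ and $\E g(Z)^2<\infty$. Then
$\hP_0\{\hat Wg(\theta^TX/\nu)\}\to\E[\omega(Z)g(Z')]$ in probability, where
$(Z,Z')$ is standard bivariate normal with correlation $\nu/\E[Z\omega]$.
\item Let $\nu>0$. If $x$ is a large enough constant and
$Y(0)=1\{\theta^TX/\nu>x\}$, then $\gEB$ is inconsistent.
\end{enumerate}
\end{theorem}

Under the outcome model,
$\gEB-\gamma=\hP_1(Y-g_0-\gamma)-\hP_0(\hat W\varepsilon)$. By the first
part, EB then keeps the rate $n^{-1/2}$ all the way to the existence
threshold, with $\E\omega^2$ replacing $P_0r^2=e^{\nu^2}$ in the variance.
By the third part, the other half of double robustness is lost at every
$\kappa>0$ below the threshold. In a randomized experiment with equal arms,
the threshold is $p\approx0.39\,n_0$.

Setting $\Delta=0$ formally recovers the threshold $\kappa=1/2$ of
\citet{wendel1962}. General bounds for the convex hull problem are given by
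\citet{hayakawa2023}, and the analogous transition for logistic regression
is due to \citet{candes2020}. We do not treat the critical case
$\Delta^2=\Delta_*^2(\kappa)$, and we do not claim these formulas for
non-Gaussian covariates.

\subsection{Piecewise Polynomials}
\label{sec:holder}

Local bases violate Assumption \ref{as:nondeg} and need a separate argument.
Consider the class of laws satisfying Assumption \ref{as:ign} for which
$X\in[0,1]^d$ has a density between $1/K$ and $K$, $\Var(Y(0)|X)\le K$, and
$\logit e(\cdot)$ and $g_0$ have H\"older norms at most $K$, of orders
$s_e>0$ and $s_g>0$. The density need not be smooth. Divide $[0,1]^d$ into
$J=h^{-d}$ cubes of side $h$, where $J\to\infty$ and $J\le n^{1-a}$ for some
fixed $a>0$. Let $\F$ consist of the functions that are polynomials of degree
at most $D$ on each cube, for a fixed $D\ge\max(s_e,s_g)$.

We also consider a generalized jackknife in the sense of
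\citet{schucany1971}. Fix $N\ge2$ and suppose $N!$ divides $n$ (otherwise
discard fewer than $N!$ units). For $j=1,\dots,N$, split the sample by index
into $j$ groups of equal size and run EB in each group. Let $\hat l_i^{(j)}$
be the weight of control $i$, scaled so that the weights in its group add up
to the number of treated units in that group. Define
\[
w_i^{\mathrm{JK}}=\frac1{n_1}\sum_{j=1}^N(-1)^{j-1}\binom Nj\hat l_i^{(j)},
\qquad\gJK=\hP_1Y-\sum_{T_i=0}w_i^{\mathrm{JK}}Y_i.
\]
The coefficients add up to one, so these weights balance $\F$ exactly. Like
the EB weights, they do not use the outcomes.

\begin{theorem}
\label{thm:holder}
Along any sequence of laws in this class, the EB weights exist with high
probability and the following hold.
\begin{enumerate}
\item $\gEB-\gamma=n^{-1}\sum_i\psi_i+O_p\{h^{s_g}(h^{s_e}+J/n)\}+o_p(n^{-1/2})$.
Moreover, $\gEB$ is efficient along every such sequence if and only if
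$h^{s_g}(h^{s_e}+J/n)=o(n^{-1/2})$. This can be arranged if and only if
$s_e+2s_g>d$.
\item If $(N+1)a>1$, then the jackknifed weights are all positive with high
probability, and
$\gJK-\gamma=n^{-1}\sum_i\psi_i+O_p(h^{s_e+s_g})+o_p(n^{-1/2})$. Hence
$\gJK$ is efficient for suitable $h$ and $N$ whenever $s_e+s_g>d/2$.
\end{enumerate}
\end{theorem}

Estimating $\mu$ amounts to estimating $\E Y(0)$ with missing outcomes, for
which the rate $n^{-1/2}$ is impossible when $s_e+s_g<d/2$
\citep{robins2009}. The second part is thus optimal, apart from the boundary
case. \citet{liu2017} reach the same threshold with higher order
$U$-statistics and preliminary fits of both regressions. Here it is reached
by positive balancing weights alone.

\subsection{Three Counterexamples}
\label{sec:counter}

The last examples show which parts of Theorem \ref{thm:main} cannot be
improved. In the first two, $T$ is independent of $X$, $\pi$ is a small
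enough absolute constant, and $Z\sim\Nor(0,I_p)$ is independent of the other
covariate. In all three $Y(1)=Y(0)$, so $\gamma=0$.

\begin{example}[the term $p/n$ is needed]
\label{ex:bias}
Let $X=(S,Z)$ with $S\sim\mathrm{Bernoulli}(1/2)$, and let $c(X)=SZ$ and
$Y(0)=S$. The propensity score model and Assumption \ref{as:tails} hold. If
$p\to\infty$ and $p=o(n)$, then with high probability
\[
\gEB-\gamma\le\hP_1S-\hP_0S-p/(Cn).
\]
Here $\hP_1S-\hP_0S$ is the linear term given by Theorem
\ref{thm:expansion}, so the remainder is negligible only if $p=o(\sqrt n)$.
\end{example}

\begin{example}[exponential tails are needed]
\label{ex:tails}
Fix $a\in(0,1)$, and let $\ell=(\log n)^{1/a}$ and
$p=\lfloor n/(\log n)^{(1-a)/(2a)}\rfloor=o(n)$. Let $V$ equal $1$ with
probability $1/2$, equal $-\ell$ with probability $(\log n)/n$, and equal $0$
otherwise. Put $X=(V,Z)$, $S=1\{V=1\}$ and $c(X)=(V,SZ)$, and let $Y(0)$ be
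independent standard normal noise. Both models are correct, and Assumption
\ref{as:tails} holds with $|f/K|^a$ in place of $|f|/K$. Yet
$\sqrt n\,|\gEB-\gamma|\to\infty$ in probability.
\end{example}

\begin{example}[the conditional variance matters]
\label{ex:variance}
Let $p=1$, $c(X)=X$, $P_0(X>x)=x^{-5}$ for $x\ge1$, and $r(x)\propto2-1/x$.
Let $Y(0)$ be $X^2$ times an independent standard normal variable. Then
$g_0=0\in\F$ and $\Var(Y(0))<\infty$, but $|\gEB|\to\infty$ in probability.
So the bound on $\Var(Y(0)|X)$ in Theorem \ref{thm:main} cannot be replaced
by $\Var(Y(0))<\infty$. The first claim of \citet[Theorem 1]{zhao2017}, which
is stated under the latter hypothesis, needs an additional condition of this
kind.
\end{example}

\appendix

\section{Theoretical proofs}
\label{app:proofs}

Except in Appendix \ref{app:holder}, we condition on $T_1,\dots,T_n$. The two
groups are then independent samples, and with high probability
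$n_0,n_1\ge n/(2K)$. Let $k=p+1$, and let $b=(b_1,\dots,b_k)^T$ be an
orthonormal basis of $\F$ in $L^2(P_1)$. We identify $f\in\F$ with its
coefficient vector, so that $|f(x)|\le|b(x)|\,\|f\|$. The function
$\phi(t)=e^t-1-t$ satisfies $\phi(t)\ge\min(t^2,1)/3$.

\begin{lemma}
\label{lem:tools}
\begin{enumerate}
\item If $0\le v(x)\le M$ is a fixed function, then
\[
\E\sup_{f\in\F}\big|(\hP_0-P_0)(v\,1\{|f|\ge1\})\big|\le CM\sqrt{k/n_0}.
\]
\item Let $G$ be convex on $\F$ with $G(\delta)-G(0)\ge A\|\delta\|^2-B\|\delta\|$
for $\|\delta\|\le R$, where $0\le B<AR$. Then $G$ is coercive and its
minimizers have norm at most $B/A$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a class of sets of VC dimension $V\ge1$, the expected uniform deviation
of the empirical measure is at most $C\sqrt{V/n_0}$
\citep[Theorem 8.3.23]{vershynin2018}. The sets $\{|f|\ge1\}\cap\{v>t\}$ have
VC dimension at most $Ck$ for each $t$. Integrating over $t\in[0,M]$ gives the
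first part. For the second, $G>G(0)$ on every sphere with radius in
$(B/A,R]$, and convexity does the rest.
\end{proof}

By Assumption \ref{as:nondeg} and the Paley--Zygmund inequality,
\begin{equation}
\label{eq:smallball}
P_1\{|f|\ge\|f\|/(2K)\}\ge1/(4K^2)\qquad\text{for all }f\in\F.
\end{equation}

\subsection{Existence and the first claim of Theorem \ref{thm:main}}

Choose $M=M_n\to\infty$ with $M\le\log n$ and $M^2k/n\to0$. Let
$r_M=r\,1\{r\le M\}$ and $L_M(f)=\hP_0(r_Me^f)-\hP_1f$. Then
\[
L_M(f)-L_M(0)=\hP_0\{r_M\phi(f)\}+\hP_0(r_Mf)-\hP_1f.
\]
By \eqref{eq:smallball}, Assumption \ref{as:overlap} and Lemma
\ref{lem:tools}(1), with high probability
$\hP_0[r_M1\{|f|\ge\|f\|/(2K)\}]\ge1/(8K^2)$ for all $f\in\F$. So
$\hP_0\{r_M\phi(f)\}\ge\|f\|^2/C$ whenever $\|f\|\le1$. The vector
$\hP_0(r_Mb)-\hP_1b$ has a mean of norm at most $P_1(r>M)^{1/2}$ and total
variance at most $Mk/n_0+k/n_1$, so its norm is $o_p(1)$. By Lemma
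\ref{lem:tools}(2), with high probability $L_M$ is coercive and has a
minimizer $\delta$ with $\|\delta\|=o_p(1)$. Since
$L(f)\ge L_M(f-\log M)-\log M$, the function $L$ is coercive too, and the EB
weights exist.

The weights $\tilde W=r_Me^\delta$ are nonnegative and balanced. As
$|\hP_1b|=O_p(1)$, we have $\hP_0(\tilde W\delta)=\hP_1\delta=o_p(1)$. Hence
\[
\hP_0(\hat W\log\hat W)\le\hP_0(\tilde W\log\tilde W)\le\log M+o_p(1).
\]
Let $u=\max_iw_i^{\mathrm{EB}}$. By Jensen's inequality for the remaining
weights, the left side is at least
$u\log(n_0u)+(1-u)\log(1-u)\ge u\log n_0-\log2$. So $u=o_p(1)$. Given the
covariates, $\hP_0(\hat W\varepsilon)$ has mean zero and variance at most
$Ku$, and it is therefore $o_p(1)$. If $g_0\in\F$, then
$\hP_0(\hat Wg_0)=\hP_1g_0=\mu+o_p(1)$, which proves consistency.

Suppose instead that $\log r\in\F$. Then $\hP_0(W\log r)$ is the same for all
balanced $W$, so
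\[
\hP_0\{\hat W\log(\hat W/r)\}\le\hP_0\{\tilde W\log(\tilde W/r)\}
=\hP_0(\tilde W\delta)=o_p(1).
\]
We have $\hP_0r_M=1+o_p(1)$ by Chebyshev's inequality and
$\hP_0(r-r_M)=o_p(1)$ by Markov's. Pinsker's inequality now gives
$\hP_0|\hat W-r_M|=o_p(1)$. Write $g_0=f+v$ with $f\in\F$ and $|v|\le K$. Then
\[
\hP_0(\hat Wg_0)=\hP_1f+\hP_0(r_Mv)+o_p(1)=P_1f+P_1v+o_p(1)=\mu+o_p(1),
\]
where we used that $f$ has bounded variance under $P_1$. \qed

\subsection{Proof of Theorem \ref{thm:expansion}}
\label{app:expansion}

We begin with the population problem. Fix $M$ with
$2P_1(r>M)^{1/2}\le1/(2K)$. Since $2Mt_+\le e^t+C$,
\[
P_1f=2P_1f_+-P_1|f|\le2MP_0f_+-\frac{\|f\|}{2K}\le P_0e^f+C-\frac{\|f\|}{2K}.
\]
So $P_0e^f-P_1f$ is coercive. It is also lower semicontinuous, strictly convex
where finite, and equal to $1$ at $f=0$. Hence $f^*$ exists, is unique, and
has $\|f^*\|\le C$.

Assumption \ref{as:tails} gives $\|f\|_m\le C_m\|f\|$ on $\F$, and so
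$\||b|^2\|_m\le C_mk$, for each fixed $m$. Together with $\|r^*\|_q\le C$, it
also allows differentiation at $f^*$. This gives $P_0(r^*f)=P_1f$ for
$f\in\F$.

For any event $A$ concerning $X$ we have $P_1(A)\le MP_0(A)+P_1(r>M)$. Also
$P_0(r^*<a)\le C/\log(1/a)$ for $a<1$. By \eqref{eq:smallball}, there are
therefore constants $a,\eta>0$ such that
\begin{equation}
\label{eq:smallball0}
P_0(|f|\ge a\|f\|,\ r^*\ge a)\ge3\eta\qquad\text{for all }f\in\F.
\end{equation}
In particular $P_0(r^*f^2)\ge\|f\|^2/C$, so \eqref{eq:projection} determines
$g^*$. We have $\|r^*g_0\|_q\le\|r^*Y\|_q\le C$. Taking $f=g^*$ in
\eqref{eq:projection} gives $\|g^*\|\le C$, and H\"older's inequality gives
$\|r^*\rho\|_{q'}\le C$.

\smallskip\noindent\emph{Localization.}
For a control $i$, let $L_i(f)=L(f)-e^{f(X_i)}/n_0$. Choose a constant $R>0$
such that $P_0(|u|\ge1)\le\eta/2$ for all $u\in\F$ with $\|u\|\le R$. By
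\eqref{eq:smallball0} and Lemma \ref{lem:tools}(1), with high probability the
following holds for all $f\in\F$ and all such $u$: at least $\eta n_0+1$
controls satisfy $|f|\ge a\|f\|$, $r^*\ge a$ and $|u|<1$. In that case the
Hessians of $L$ and of every $L_i$ are at least $\lambda_0I$ on the ball of
radius $R$ around $f^*$, where $\lambda_0=\eta a^3/3$.

By H\"older's inequality, $P_0\{(r^*)^2|b|^2\}\le Ck$. The gradient
$\nabla L(f^*)=\hP_0(r^*b)-\hP_1b$ has mean zero, so
$\E|\nabla L(f^*)|^2\le Ck/n$. Moreover,
\[
\E\max_i|\nabla L_i(f^*)-\nabla L(f^*)|^2
\le n_0^{-2}\sum_{T_i=0}\E\,r^*(X_i)^2|b(X_i)|^2\le Ck/n.
\]
Let $\tau=M'\sqrt{k/n}$. Let $\mathcal E$ be the event that the Hessian bounds
hold and all these gradients have norm at most $\lambda_0\tau/2$. This event
depends only on the covariates. By taking the constant $M'$ large, we can make
$\liminf\Prob(\mathcal E)$ as close to one as we like, so it suffices to bound
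the remainders on $\mathcal E$. For large $n$ we have $\tau<R$. By Lemma
\ref{lem:tools}(2), on $\mathcal E$ the functions $L$ and $L_i$ then have
unique minimizers $\hat f$ and $\hat f_i$, all within $\tau$ of $f^*$.

\smallskip\noindent\emph{Leaving one out.}
Let $u_i=\hat f_i-f^*$ if $L_i$ has a unique minimizer and it lies within
$\tau$ of $f^*$. Otherwise let $u_i=0$. Then $u_i$ is independent of
$(X_i,Y_i)$ and $\|u_i\|\le\tau$. Put $\delta=\hat f-f^*$ and
\[
\delta_i=\delta(X_i),\qquad U_i=u_i(X_i),\qquad
D_i=r^*(X_i)\,e^{U_i}\,|b(X_i)|^2/(\lambda_0n_0).
\]

\begin{lemma}
\label{lem:loo}
On $\mathcal E$, we have $U_i-D_i\le\delta_i\le U_i$ for every control $i$.
\end{lemma}

\begin{proof}
We have $\nabla L_i(\hat f_i)=0$ and
$\nabla L_i(\hat f)=-e^{\hat f(X_i)}b(X_i)/n_0$. Strong convexity of $L_i$ on
the segment between these points gives
\[
\frac{e^{\hat f(X_i)}}{n_0}(U_i-\delta_i)\ge\lambda_0\|\hat f-\hat f_i\|^2
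\ge\lambda_0\frac{(U_i-\delta_i)^2}{|b(X_i)|^2}.
\]
So $U_i-\delta_i\ge0$, which is \eqref{eq:monotone}. It follows that
$e^{\hat f(X_i)}\le r^*(X_i)e^{U_i}$, and then that $U_i-\delta_i\le D_i$.
\end{proof}

Condition on $u_i$ and apply Assumption \ref{as:tails}. For each fixed $m$ and
large $n$, we get $\E|U_i|^m\le C_m\tau^m$ and $\E e^{m|U_i|}\le2$. As $q>2$,
H\"older's inequality then gives $(\E D_i^2)^{1/2}\le C\tau^2$. Since
$\phi'\ge-1$, Lemma \ref{lem:loo} implies that on $\mathcal E$
\[
0\le\phi(\delta_i)\le U_i^2e^{|U_i|}+D_i,\qquad
|e^{\delta_i}-1|\le|U_i|e^{|U_i|}+e^{U_i}\min(D_i,1).
\]
Consequently, for each fixed $m\ge2$,
\begin{equation}
\label{eq:moments}
\E[1_{\mathcal E}\,\phi(\delta_i)^2]\le C\tau^4,\qquad
\E[1_{\mathcal E}\,|e^{\delta_i}-1|^m]\to0.
\end{equation}

\smallskip\noindent\emph{The remainders.}
Put $\xi=r^*\rho$. We have $\hP_0(\hat Wg^*)=\hP_1g^*$ by balance, and
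$\mu=P_1g^*+P_0(r\rho)$ and $P_0\xi=0$. Hence $\hat\mu-\mu$ equals the first
line of \eqref{eq:expansion} plus
\[
\hP_0(\xi\delta)+\hP_0\{\xi\phi(\delta)\}+\hP_0\{r^*(e^\delta-1)\varepsilon\}.
\]
By \eqref{eq:projection}, $P_0(\xi b)=0$. So
$\E|\hP_0(\xi b)|^2\le P_0(\xi^2|b|^2)/n_0\le C\|\xi\|_{q'}^2k/n$. On
$\mathcal E$ the first term is at most $\tau|\hP_0(\xi b)|$ in absolute value,
which is $O_p(\|\xi\|_{q'}k/n)$. For the second term, \eqref{eq:moments} and
the Cauchy--Schwarz inequality give
\[
\E[1_{\mathcal E}|\hP_0\{\xi\phi(\delta)\}|]\le C\|\xi\|_2\tau^2.
\]
Given the covariates, the errors $\varepsilon_i$ are independent and centered.
With $m=2q/(q-2)$, the third term therefore satisfies
\[
n_0\E\big[1_{\mathcal E}(\hP_0\{r^*(e^\delta-1)\varepsilon\})^2\big]
\le\|r^*\varepsilon\|_q^2\,\big(\E[1_{\mathcal E}|e^{\delta_i}-1|^m]\big)^{2/m}\to0.
\]
This proves \eqref{eq:expansion}, and with it the second claim of Theorem
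\ref{thm:main}. \qed

\subsection{Proof of Proposition \ref{prop:converse}}

Pass to a subsequence along which $p\ge\ell=\lfloor\kappa n\rfloor$ for some
$\kappa>0$. Let $\bar b$ be a vector of $\ell$ orthonormal elements of $\F$
with $P_1\bar b=0$, and let $m=\hP_1\bar b$. Then $\E|m|^2=\ell/n_1$, and
\[
\Var|m|^2\le n_1^{-3}P_1|\bar b|^4+2\ell/n_1^2=O(1/n).
\]
So $1/C\le|m|^2\le C$ with high probability.

The function $v=m^T\bar b$ is independent of the controls, and it satisfies
$P_1v=0$, $\hP_1v=|m|^2$ and $\|v\|=|m|$. Conditioning on the treated units
and using Chebyshev's inequality, we get $\hP_0(rv)=o_p(1)$, and
$\hP_0v^2\le C$ with high probability. By balance,
$\hP_0\{(W-r)v\}=|m|^2+o_p(1)$. The Cauchy--Schwarz inequality gives
$\hP_0(W-r)^2\ge1/C$ with high probability.

Let $\Xi=\sqrt{n_0}\,\hP_0\{(W-r)\varepsilon\}$. Given the covariates, $\Xi$
has second moment at least $\hP_0(W-r)^2/K$ and fourth moment at most
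$C\{\hP_0(W-r)^2\}^2$. By the Paley--Zygmund inequality, $\Xi$ does not tend
to zero in probability. Since $g_0\in\F$, balance and \eqref{eq:two-sample}
show that efficiency is equivalent to $\Xi=o_p(1)$. \qed

\subsection{Proof of Theorem \ref{thm:gauss}}

Condition on the treated units. Choose orthonormal vectors $v_1,v_2$ whose
span contains $\theta$ and $\hP_1X$, with $\theta=\nu v_1$ (fix $v_1$ in
advance if $\nu=0$) and $v_2^T\hP_1X\ge0$. The coordinates
$m\in\mathbb R^2$ of $\hP_1X$ converge in probability to
$m_\infty=(\nu,(\Delta^2-\nu^2)^{1/2})$. Split each control $X_i$ into its
coordinates $A_i\in\mathbb R^2$ in this plane and the remaining coordinates
$B_i\in\mathbb R^{p-2}$. These are independent standard normal vectors. Let
\[
\W=\{W\ge0:\ \hP_0W=1,\ \hP_0(WA)=m\}.
\]
A vector $W\in\W$ is balanced if and only if $\sum_iW_iB_i=0$. Write
$\|W\|_n^2=\hP_0W^2$ and $\langle W,W'\rangle_n=\hP_0(WW')$.

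\smallskip\noindent\emph{Gaussian comparison.}
Let $G\in\mathbb R^{n_0}$ and $G'\in\mathbb R^{p-2}$ be new independent
standard normal vectors. For a fixed compact set $\W'$, let
\[
\Phi=\min_{W\in\W'}\Big|\sum_iW_iB_i\Big|,\qquad
\Phi'=\min_{W\in\W'}(|W||G'|-G^TW)_+.
\]
The Gaussian min-max theorem (\citealp{gordon1988};
\citealp[Theorem 3]{thrampoulidis2015}), with the unit ball as the set of
maximization, states that $\Prob(\Phi<x)\le2\Prob(\Phi'\le x)$ for all $x$. If
$\W'$ is convex, it also gives $\Prob(\Phi>x)\le2\Prob(\Phi'\ge x)$.

Put $\kappa_n=|G'|^2/n_0$, which tends to $\kappa$. Call $W\in\W$
\emph{admissible} if $\hP_0(WG)\ge\sqrt{\kappa_n}\,\|W\|_n$. Condition on the
$A_i$ and let $x\downarrow0$. For compact sets $\W'\subset\W$ that do not
depend on the $B_i$, $G$ or $G'$, we obtain two rules.
\begin{itemize}
\item[(a)] If with high probability $\W'$ has no admissible point, then with
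high probability it has no balanced point.
\item[(b)] If $\W'$ is convex and has an admissible point with high
probability, then it has a balanced point with high probability.
\end{itemize}

\smallskip\noindent\emph{Above the threshold.}
There is a $t>0$ with
\begin{equation}
\label{eq:certificate}
t^2/\Delta^2+\E(Z-t)_+^2/\kappa<1.
\end{equation}
For $\kappa<1/2$, take $\Prob(Z>t)=\kappa$ and use
$\E(Z-t)_+^2=\kappa-t\E(Z-t)_+$. For $\kappa\ge1/2$, take $t$ small and use
$\E(Z-t)_+^2=1/2-t\E|Z|+O(t^2)$.

Suppose $W$ is admissible. Let $M_n$ be the length and $v$ the direction of
the vector $(m,\sqrt{\kappa_n}\|W\|_n)\in\mathbb R^3$, and let
$Z_{v,i}=v^T(A_i,G_i)$. Then
\[
M_n\le\hP_0(WZ_v)\le t+\|W\|_n\|(Z_v-t)_+\|_n
\le M_n\Big(\frac{t^2}{|m|^2}+\frac{\|(Z_v-t)_+\|_n^2}{\kappa_n}\Big)^{1/2}.
\]
The law of large numbers holds uniformly over $v$ in the unit sphere of
$\mathbb R^3$. So with high probability this contradicts
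\eqref{eq:certificate}, and rule (a) gives nonexistence.

\smallskip\noindent\emph{The limiting problem.}
Now let $\Delta^2<\Delta_*^2(\kappa)$ and $\Prob(Z>t)=\kappa$. The function
$\omega_0=(Z-t)_+/\E(Z-t)_+$ has $M_0=\E[Z\omega_0]=\kappa/\E(Z-t)_+$ and
$M_0^2-\kappa\E\omega_0^2=\Delta_*^2(\kappa)$. It is therefore strictly
feasible for the convex problem \eqref{eq:limit}. The entropy inequality
$\E[Z\omega]\le\E[\omega\log\omega]+\log\E e^Z$ shows that feasible points with
bounded objective are bounded in $L^2$. The objective is strictly convex and
continuous on the nonnegative cone of $L^2$. So there is a unique minimizer
$\omega$; call its value $H$.

By Slater's condition, the inequality constraint has a multiplier
$\beta\ge0$. The constant $1$ is infeasible, so $\beta>0$ and the constraint is
active: $M=\E[Z\omega]$ satisfies $M^2=\Delta^2+\kappa\E\omega^2$. Put
$\lambda=\beta\kappa/M$. Linearizing the constraint, we see that $\omega$
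minimizes $\E[\omega'\log\omega']+\E[\omega'(\lambda\omega-\beta Z)]$ over
square integrable densities $\omega'$. The minimizer is the Gibbs density, so
for some constant $\alpha$,
\begin{equation}
\label{eq:kkt}
\log\omega+\lambda\omega=\alpha+\beta Z,\qquad H=\alpha+\beta\Delta^2/M.
\end{equation}
The second identity follows by integrating the first against $\omega$.

\smallskip\noindent\emph{Existence.}
Define the standard normal variables
\[
Z_i^*=\frac{m_\infty^TA_i+(\kappa\E\omega^2)^{1/2}G_i}{M},\qquad
Z_i^0=\frac{m_\infty^TA_i+(M_0^2-\Delta^2)^{1/2}G_i}{M_0},
\]
and put $W_i^*=\omega(Z_i^*)$. Fix $\eta\in(0,1)$, and let
$\W_\eta=\{W\in\W:\hP_0(W\log W)\le H+\eta\}$. For a small constant $\zeta>0$,
the variables $V_i=(1-\zeta)W_i^*+\zeta\omega_0(Z_i^0)$ satisfy
\[
\E V=1,\quad\E[VA]=m_\infty,\quad\E[VG]>(\kappa\E V^2)^{1/2},\quad
\E[V\log V]<H+\eta.
\]
Let $\chi(A)=(1,A^T)^T1\{|A|\le1\}$. As $V>0$, the matrix $\E[V\chi\chi^T]$ is
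nonsingular. By the law of large numbers, there is a vector $y=o_p(1)$ such
that $W_i=V_i\{1+y^T\chi(A_i)\}$ satisfies the three equations defining $\W$.
With high probability this $W$ is admissible and lies in $\W_\eta$. It also has
$\min_iW_i\ge1/n$, because \eqref{eq:kkt} gives
$\omega(z)\ge\min(1,e^{\alpha-\lambda-\beta|z|})$ and
$\max_i|Z_i^*|=O_p(\sqrt{\log n})$.

By rule (b), with high probability $\W_\eta\cap\{\min_iW_i\ge1/n\}$ contains a
balanced point. The minimizer of $\hP_0(W\log W)$ among nonnegative balanced
weights is then strictly positive, since $t\log t$ has slope $-\infty$ at zero.
So $\hat W$ exists and lies in $\W_\eta$.

\smallskip\noindent\emph{Stability.}
All bounds in this step are uniform over admissible $W\in\W_\eta$. The entropy
inequality gives
$\sqrt{\kappa_n}\|W\|_n\le\hP_0(WG)\le H+1+\log\hP_0e^G$, so $\|W\|_n\le C$
with high probability. Using $x\log(x/y)\ge x-y$, then \eqref{eq:kkt}, and then
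admissibility, we find
\begin{align*}
H+\eta&\ge\hP_0(W\log W^*)-o_p(1)
=\alpha+\beta\hP_0(WZ^*)-\lambda\langle W,W^*\rangle_n-o_p(1)\\
&\ge H+\lambda\big(\|W\|_n\|W^*\|_n-\langle W,W^*\rangle_n\big)-o_p(1).
\end{align*}
With $x=\|W\|_n/\|W^*\|_n$, this gives $\|W-xW^*\|_n^2\le C\eta+o_p(1)$. Since
$\hP_0W=1$ and $\hP_0W^*\to1$, it follows that
$\|W-W^*\|_n\le C\sqrt\eta+o_p(1)$.

Let $F(W)$ be either $\|(W-x)_+\|_n$ for a fixed $x\ge0$, or
$\hP_0\{Wg(v_1^TX)\}$. Then $F$ depends only on $W$ and the $A_i$. It is
Lipschitz for $\|\cdot\|_n$, with a constant that is bounded with high
probability, and $F(W^*)$ tends to its population value $F_\infty$. For a large
enough $C$, with high probability the compact set
$\{W\in\W_\eta:|F(W)-F_\infty|\ge C\sqrt\eta\}$ has no admissible point. By rule
(a) it does not contain $\hat W$. As $\eta$ is arbitrary,
$F(\hat W)\to F_\infty$.

The second choice of $F$ proves part 2. The first choice gives
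$\hP_0\hat W^2\to\E\omega^2$ when $x=0$, and $\max_i\hat W_i^2/n_0\to0$ on
letting $x\to\infty$. Lindeberg's theorem completes part 1.

For part 3, \eqref{eq:kkt} implies $\omega(z)\le C(1+|z|)$. So for $x\ge1$ the
limit of $\hat\mu$ is at most $C(1+x)\Prob(Z>x)$. For large $x$ this is smaller
than $\mu=\Prob(Z>x-\nu)$. \qed

\subsection{Proof of Theorem \ref{thm:holder}}
\label{app:holder}

Here we do not condition on the treatments, and $\E_n$ denotes the average over
all $n$ units. Let $l(x)=e(x)/\{1-e(x)\}$. The scaled weights
$n_1w_i^{\mathrm{EB}}$ are the exponentials of the minimizer of
$\E_n[(1-T)e^f-Tf]$, and this problem separates over the cubes. On a cube, all
norms of a polynomial of degree at most $D$ are equivalent, uniformly after
rescaling.

Let $l^*$ be the exponential of the minimizer of $\E[(1-T)e^f-Tf]$. Applying
Lemma \ref{lem:tools}(2) on each cube, at the Taylor polynomial of $\log l$,
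gives $\sup|\log l^*-\log l|\le Ch^{s_e}$. Since $l^*$ is proportional to
$r^*$, the function $g^*$ in \eqref{eq:projection} is the projection of $g_0$
for the weight $(1-T)l^*$. Comparing it with the Taylor polynomial of $g_0$
gives $\sup|\rho|\le Ch^{s_g}$.

\smallskip\noindent\emph{Expansion in one cube.}
On a cube $A$, choose a polynomial basis $b$ with
$J\E[1_A(1-T)l^*bb^T]=I$. Then $|b|\le C$ on $A$. Write the fitted weight as
$l^*e^\delta$, with $\delta=b^T\vartheta_A$ on $A$. Let $Z_A$ be the vector of
the quantities $J(\E_n-\E)[1_Av]$, where $v$ runs over the products of
\[
T,\qquad(1-T)l^*,\qquad(1-T)l^*h^{-s_g}\rho
\]
with the monomials in $b$ of degree at most $N+1$. This vector has fixed
length, and each $v$ is bounded. Put $\epsilon_n=(J\log n/n)^{1/2}$. Then
$\E|Z_A|^2\le CJ/n$, and Bernstein's inequality gives
$\E\max_A|Z_A|^m\le C_m\epsilon_n^m$ for each fixed $m$.

The loss on $A$, multiplied by $J$, has gradient $O(|Z_A|)$ at $\vartheta=0$.
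When $|Z_A|$ is small, its Hessian is bounded below for $|\vartheta|\le1$. By
Lemma \ref{lem:tools}(2), with high probability every $\vartheta_A$ exists and
$|\vartheta_A|\le C|Z_A|$. In particular $\sup|\delta|=o_p(1)$.

Expand the exponential to order $N$ in the equation
$J\E_n[1_A\{(1-T)l^*e^\delta-T\}b]=0$. This gives
\[
\vartheta_A=\Gamma_A(\vartheta_A,Z_A)+O(|Z_A|^{N+1}),
\]
where $\Gamma_A$ is a polynomial with bounded coefficients. Each of its
monomials either contains a coordinate of $Z_A$ or has degree at least two in
$\vartheta$. So $\Gamma_A(\cdot,Z_A)$ has Lipschitz constant $O(|Z_A|)$ on the
ball $|\vartheta|\le C|Z_A|$. Iterating it $N$ times from zero expresses
$\vartheta_A$ as a polynomial in $Z_A$, up to an error $O(|Z_A|^{N+1})$.

Now consider $R_n=\E_n[(1-T)l^*(e^\delta-1)\rho]$, and expand the exponential
once more. Because $\E[1_A(1-T)l^*\rho b]=0$, there is no term of degree one in
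$Z_A$. We obtain
\begin{equation}
\label{eq:poly}
R_n=\Pi_n+O_p(h^{s_g}\epsilon_n^{N+1}),\qquad
\Pi_n=\frac{h^{s_g}}J\sum_AG_A(Z_A).
\end{equation}
Each $G_A$ is a polynomial with bounded coefficients whose monomials have
degrees between $2$ and $N$. These coefficients depend on the law and on $\F$,
but not on the number of observations. In particular, with high probability
$|R_n|\le Ch^{s_g}J^{-1}\sum_A|Z_A|^2$, so $R_n=O_p(h^{s_g}J/n)$.

Replacing one observation changes at most two of the vectors $Z_A$, each by
$O(J/n)$. It thus changes $\Pi_n$ by at most
$Ch^{s_g}n^{-1}(1+\max_A|Z_A|^N)$. The Efron--Stein inequality gives
\begin{equation}
\label{eq:var}
\Var\,\Pi_n\le Ch^{2s_g}/n=o(1/n).
\end{equation}

\smallskip\noindent\emph{The estimator.}
Let $\zeta=T(Y-g^*-\gamma)-(1-T)l^*(Y-g^*)$. By balance,
\begin{equation}
\label{eq:decomp}
\frac{n_1}n(\gEB-\gamma)=\E_n\zeta-\E_n[(1-T)l^*(e^\delta-1)\varepsilon]-R_n.
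\end{equation}
The middle term is $o_p(n^{-1/2})$, by its variance given the covariates and
treatments. We have $\E(\zeta-\pi\psi)^2\to0$, so
$\E_n\zeta=\pi\E_n\psi+\E\zeta+o_p(n^{-1/2})$. Finally
\[
\E\zeta=\E[(1-T)(l-l^*)\rho]=O(h^{s_e+s_g}).
\]
This proves the expansion in part 1. For $h\asymp n^{-1/(d+s_e)}$ its remainder
is of order $n^{-(s_e+s_g)/(d+s_e)}$, which is $o(n^{-1/2})$ when $s_e+2s_g>d$.

\smallskip\noindent\emph{Necessity.}
Take $X$ uniform and $e(\cdot)=1/3$, so that $l^*=l=1/2$. After rescaling to the
unit cube, $|b|^2$ is a fixed polynomial of degree $2D>D$. Choose a small smooth
function $\chi$, compactly supported in the open unit cube, that is orthogonal
to all polynomials of degree at most $D$ but not to $|b|^2$. Let $\chi_h$
consist of a rescaled copy of $\chi$ on each cube, and let
$Y(0)=Y(1)=h^{s_g}\chi_h(X)$. This law is in the class, $\rho=g_0$, and
$\E\zeta=0$.

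With $N=2$ in \eqref{eq:poly}, we have $G_A=Z_1^TZ_0+Z_0^TMZ_0/2$, where
\begin{gather*}
Z_0=J\E_n[1_A\{T-(1-T)l\}b],\qquad Z_1=J\E_n[1_A(1-T)l\chi_hb],\\
M=J\E[1_A(1-T)l\chi_hbb^T].
\end{gather*}
Direct calculation gives $\E Z_0Z_0^T=(J/n)(1+l)I$ and
$\E Z_1^TZ_0=-(J/n)\,l\,\mathrm{tr}M$. So $\E G_A=(J/n)\,\mathrm{tr}M/4$, where
$\mathrm{tr}M$ is a nonzero constant. As $\epsilon_n^3=o(J/n)$,
\eqref{eq:poly}--\eqref{eq:decomp} show that efficiency forces
$h^{s_g}J/n=o(n^{-1/2})$. Under this condition, $R_n=o_p(n^{-1/2})$ for every
sequence of laws in the class.

Keep the same outcome, and now take $\log l=-\log2+h^{s_e}\chi_h$. Then
$l-l^*=(h^{s_e}\chi_h-f)/2+O(h^{2s_e})$ for some $f\in\F$ that is $O(h^{s_e})$,
and $\rho=h^{s_g}\{\chi_h+O(h^{s_e})\}$. Since $\chi_h$ is orthogonal to $\F$,
we get $\E\zeta=h^{s_e+s_g}\{\int\chi^2/3+o(1)\}$. So efficiency also forces
$h^{s_e+s_g}=o(n^{-1/2})$. Multiplying the two necessary conditions gives
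$h^{s_e+2s_g-d}\to0$, that is, $s_e+2s_g>d$.

\smallskip\noindent\emph{The jackknife.}
The coefficients $a_j=(-1)^{j-1}\binom Nj$ satisfy $\sum_ja_j=1$ and
$\sum_ja_jj^m=0$ for $1\le m\le N-1$. Each $\hat l_i^{(j)}$ equals
$l^*(X_i)\{1+o_p(1)\}$ uniformly in $i$, so the jackknifed weights are positive
with high probability.

Apply \eqref{eq:decomp} in each group, average over the groups of the $j$th
split, and combine the splits with the coefficients $a_j$. The left side becomes
$(n_1/n)(\gJK-\gamma)$. The term $\E_n\zeta$ is unchanged, and the middle term
is still $o_p(n^{-1/2})$. The error in \eqref{eq:poly} is $o_p(n^{-1/2})$
because $(N+1)a>1$.

It remains to treat the polynomial terms. By the moment--cumulant formula, the
expectation of a product of at most $N$ centered sample means is a polynomial in
the reciprocal of the sample size, of degree at most $N-1$ and with no constant
term. So in a group of size $n/j$, the polynomial term has mean
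$\sum_{m=1}^{N-1}\beta_m(j/n)^m$, with coefficients $\beta_m$ that do not depend
on $j$. The combination of these terms therefore has mean exactly zero, and its
variance is $o(1/n)$ by \eqref{eq:var}. This proves the expansion in part 2. If
$s_e+s_g>d/2$, take $J\asymp n^{1-a}$ with $a$ so small that
$(1-a)(s_e+s_g)>d/2$. \qed

\subsection{Proofs for Section \ref{sec:counter}}

The first two examples share a lemma. Let $N$ be the number of controls with
$S=1$. Let $\bar z$ be the average of $Z_i$ over these controls, and let
$\Lambda(\vartheta)$ be the logarithm of the average of $e^{\vartheta^TZ_i}$ over
them. Put $m=\hP_1(SZ)$.

\begin{lemma}
\label{lem:tilt}
Let $p\to\infty$ and $p=o(n)$, and let $\pi$ be a small enough constant. With
high probability, every $\vartheta$ such that $\nabla\Lambda(\vartheta)=tm$ for
some $t\ge1$ satisfies $\Lambda(\vartheta)\ge p/(Cn)$.
\end{lemma}

\begin{proof}
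Up to factors $1+o_p(1)$, we have $|m|^2=p/(2n\pi)$ and
$|\bar z|^2=2p/\{n(1-\pi)\}$. So $|\bar z|\le|m|/384$ with high probability if
$\pi$ is small. Conditioning on $m$ gives
$\Lambda(m)=|m|^2/2+O_p(|m|/\sqrt n)$, which is at most $3|m|^2/4$ with high
probability. By convexity and Jensen's inequality,
\[
\tfrac34|m|^2\ge\Lambda(\vartheta)+tm^T(m-\vartheta)\ge t|m|^2-(t+1)|m||\vartheta|.
\]
Hence $|\vartheta|\ge|m|/8$.

By Lemma \ref{lem:tools}(1), with high probability, for every $u$ at least half
of the $N$ controls have $|u^TZ_i|\ge|u|/2$. For $|u|=|m|/8$, averaging
$\phi(u^TZ_i)$ gives
\[
e^{\Lambda(u)}-1\ge|u|^2/24-|u||\bar z|\ge|u|^2/48.
\]
As $\Lambda$ is convex and $\Lambda(0)=0$, the resulting lower bound on $\Lambda$
extends to all vectors of length at least $|m|/8$.
\end{proof}

In both examples the weights exist with high probability by Theorem
\ref{thm:main}. Let $\vartheta$ be the coefficient of $SZ$ in $\hat f$, and let
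$M_1\le1$ be the total weight of the controls with $S=1$. Balance of $SZ$ reads
$M_1\nabla\Lambda(\vartheta)=m$, so $\Lambda(\vartheta)\ge p/(Cn)$ by the lemma.

\begin{proof}[Proof for Example \ref{ex:bias}]
Here $\hat\mu=M_1=Ne^{\Lambda(\vartheta)}/(n_0-N+Ne^{\Lambda(\vartheta)})$. Since
$N/n_0=\hP_0S\to1/2$, this is at least $\hP_0S+p/(Cn)$.
\end{proof}

\begin{proof}[Proof for Example \ref{ex:tails}]
The tail condition holds because $\Var(V)\to1/4$ and
$n^{-1}\log n\cdot\exp\{(\ell/2)^a\}\to0$. It implies Assumption
\ref{as:nondeg}. Write $\hat f=\alpha+\beta V+S\vartheta^TZ$. With high
probability there are between $1$ and $2\log n$ controls with $V=-\ell$. Let $u$
be their total weight.

Suppose $u\le n^{-1/4}$. By balance of $V$, the controls with $V=1$ and those with
$V=0$ each have total weight $1/2+o_p(n^{-1/5})$. Each set also makes up a fraction
$1/2+o_p(n^{-1/5})$ of the controls. So $\alpha$ and
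$\alpha+\beta+\Lambda(\vartheta)$ are both $o_p(n^{-1/5})$, and hence
$\beta\le-p/(Cn)$. As $\ell p/(n\log n)\to\infty$, a control with $V=-\ell$ then has
weight $e^{\alpha-\beta\ell}/n_0>1$, which is impossible.

So with high probability $u>n^{-1/4}$, and
$\sum_i(w_i^{\mathrm{EB}})^2\ge n^{-1/2}/(2\log n)$. Given the covariates, $\gEB$ is
normal with at least this variance.
\end{proof}

\begin{proof}[Proof for Example \ref{ex:variance}]
All statements hold with high probability. The weights exist and are proportional
to $e^{\vartheta X_i}$, with $\vartheta>0$ because $P_1X>P_0X$. The largest control
covariate $X_{\max}$ exceeds $n^{1/5}/\log n$. If $\vartheta\ge n^{-1/5}\log^3n$,
then the controls below $X_{\max}/2$ would have total weight $o(1)$, and the
weighted mean would diverge. So $\vartheta<n^{-1/5}\log^3n$.

Put $t=n^{1/5}/\log^4n$. Every control with $X_i\le t$ has weight at most
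$\{1+o(1)\}/n_0$. By balance,
$\sum_{X_i>t}w_i^{\mathrm{EB}}X_i\ge P_1X-P_0X-o_p(1)$. This sum has at most
$2\log^{20}n$ terms, so
$\max_iw_i^{\mathrm{EB}}X_i^2\ge t/(C\log^{20}n)\to\infty$. Given the covariates,
$\gEB$ is normal with at least this standard deviation.
\end{proof}

\end{document}
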